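\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, enumerate, hyperref, fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\Subfields}{\operatorname{Sub}(\Qbar)}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Rt}{Rt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Universal definitions in infinite extensions of $\Q$]{Universal definitions of the ring of integers\\ in infinite algebraic extensions of $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

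\begin{abstract}
For each $m\geq 2$ we give one universal formula, without parameters, that defines the ring of integers $\OO_L$ in every field $L\subseteq\Qbar$ whose degree is not divisible by $m$. This extends the theorems of Koenigsmann and Park from number fields to all algebraic fields whose supernatural degree differs from that of $\Qbar$, among them the constructible numbers and all $p$-adic Lie extensions. Every such field is undecidable, and we determine all of its definable sets. The results are sharp in several senses. For example, there is a Galois extension of $\Q$ with finite local degrees in which $\OO_L$ is definable, but neither universally nor existentially. The main tools are the reciprocity law for the Brauer group and an existential formula which recognizes, uniformly over all number fields, the elements that vanish wherever a given central simple algebra ramifies.
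\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Write $\Subfields$ for the space of subfields of $\Qbar$, topologized as a subset of $2^{\Qbar}$, and $\OO_L$ for the ring of algebraic integers in $L\in\Subfields$. Koenigsmann \cite{K16} and Park \cite{P13} proved that $\OO_L$ is universally definable in $L$ when $L$ is a number field. Eisentr\"ager, Miller, Springer and Westrick \cite{EMSW} proved that the fields with this property form a meager set, and asked whether universal and first-order definability nevertheless persist in many infinite extensions. We show that both persist under the weakest possible hypothesis on the degree.

Say that $m$ \emph{divides} $[L:\Q]$ if $m$ divides the degree of some number field contained in $L$. As in \cite{MRS24}, call $L$ \emph{big} if every positive integer divides $[L:\Q]$, that is, if $L$ has the same supernatural degree as $\Qbar$.

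\begin{thm}[Theorem \ref{thm:universal}]
\label{thm:intro-universal}
For every $m\geq 2$ there is a universal formula in the language of rings, without parameters, that defines $\OO_L$ in every $L\in\Subfields$ with $m\nmid[L:\Q]$. In particular, $\OO_L$ is universally definable in every algebraic field that is not big.
\end{thm}

There is no Galois hypothesis and no condition on local degrees or ramification. The theorem covers all pro-$p$ and $p$-adic Lie extensions of number fields, the compositum of all fields of degree at most $d$, the field of constructible numbers, and the fixed fields of the Sylow subgroups of $\operatorname{Gal}(\Qbar/\Q)$. It also gives a single universal formula for all number fields of odd degree, and another for all number fields of degree at most $d$.

From $\OO_L$ we pass to $\Z$, with control of the quantifiers.

\begin{thm}[Theorem \ref{thm:Z}]
\label{thm:intro-Z}
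If $L$ is not big, then $\Z$ is $\forall\exists\forall$-definable in the field $L$, without parameters. If the Galois closure of $L$ over $\Q$ is not big, then $\Z$ is $\forall\exists$-definable. In particular, every algebraic field with a decidable theory is big.
\end{thm}

We can then say exactly which sets are definable. Fix a computable presentation of $\Qbar$, and let $\Rt(L)$ be the set of polynomials in $\Q[T]$ with a root in $L$. Every $L$ has an isomorphic copy in $\Subfields$ that is computable from $\Rt(L)$; see Lemma \ref{lem:copy}.

\begin{thm}[Theorem \ref{thm:allsets}]
\label{thm:intro-allsets}
Suppose that $L$ is not big and is computable from $\Rt(L)$. A subset of $L^k$ is definable without parameters if and only if it is invariant under $\Aut(L)$ and arithmetical in $\Rt(L)$.
\end{thm}

For instance, the definable relations on the field of real constructible numbers, which has no nontrivial automorphisms, are precisely the arithmetical ones.

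Since $\OO_{\Qbar}$ is not definable in $\Qbar$, the hypothesis on the degree cannot be weakened. Our last theorem gives three finer senses in which Theorem \ref{thm:intro-universal} is sharp. Put $X_m=\{L\in\Subfields: m\nmid[L:\Q]\}$, a closed subspace of $\Subfields$.

\begin{thm}[Corollary \ref{cor:degrees} and Theorems \ref{thm:notexist}, \ref{thm:neither}]
\label{thm:intro-sharp}
\leavevmode
\begin{enumerate}[(i)]
\item Let $D$ be a nonempty set of positive integers. There is a universal formula defining $\OO_K$ in all number fields $K$ with $[K:\Q]\in D$ if and only if some positive integer divides no member of $D$.
\item For a comeager set of $L\in X_m$, and for the fixed field $L$ of any Sylow subgroup of $\operatorname{Gal}(\Qbar/\Q)$, the ring $\OO_L$ is universally but not existentially definable.
\item There is a Galois extension $L/\Q$, all of whose local degrees are finite, in which $\OO_L$ is $\forall\exists$-definable but neither universally nor existentially definable.
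\end{enumerate}
\end{thm}

The negative statements in (ii) and (iii) allow parameters.

\subsection{Outline of the paper}
Section \ref{sec:background} collects the facts we need about central simple algebras and explains how to use such algebras as variables. In Section \ref{sec:radical} we find an existential formula saying that an element vanishes at every prime where an algebra is not split. The formula is the same for all number fields, and it works in composite degree and at wild primes.

Section \ref{sec:universal} proves Theorem \ref{thm:intro-universal}. The idea is to fix an algebra of degree $m$ over $\Q$ that ramifies at $2$ and $3$, and to ask whether its ramification above $2$ can be separated from its ramification above $3$, allowing new ramification only at the poles of $x$. This can be done when $x$ has a pole. When $x$ has none, reciprocity forbids it unless $m$ divides the degree.

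Theorems \ref{thm:intro-Z} and \ref{thm:intro-allsets} are proved in Section \ref{sec:Z}, and the undefinability results in Section \ref{sec:limits}.

\subsection{Previous work on rings of integers in algebraic fields}
J.~Robinson defined $\Z$ in $\Q$ and in each number field \cite{Rob49,Rob59}. Rumely \cite{Rum80} made the definitions uniform and showed that finite sequences can be coded in global fields; Theorem \ref{thm:intro-allsets} is modelled on his work. Poonen \cite{Poo09} used traces in quaternion algebras to get a uniform $\forall\exists$-definition of $\OO_K$. The plan of combining Jacobson radicals with reciprocity to get a universal definition is Koenigsmann's \cite{K16}. It was carried over to number fields by Park \cite{P13} and recast in terms of the Brauer group by Daans \cite{Daa21}. Dittmann \cite{Dit18} brought in algebras of higher prime degree; see also Hu \cite{Hu26}. Sections \ref{sec:radical} and \ref{sec:universal} build on these ideas, but the universal definitions just cited each depend on a fixed global field.

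For number fields the existential problem has recently moved a great deal. Hilbert's Tenth Problem over $\Q$ has been answered negatively \cite{OAI}. Bhargava and Burungale \cite{BB26} show that $\Z$ and $\OO_K$ are existentially definable in every totally real number field $K$, and that $\Z$ is so in every number field satisfying the $abc$ conjecture. We use none of this. Theorem \ref{thm:intro-sharp}(ii) shows that the existential results, unlike the universal ones, do not extend to all non-big fields.

In infinite extensions, first-order definitions of $\OO_L$ were found by Videla \cite{Vid00}, Fukuzaki \cite{Fuk12} and Shlapentokh \cite{Shl18}, under boundedness conditions on local degrees. We have found no universal definition for an infinite extension in the literature. Dittmann and Fehm \cite{DF21} showed that $\OO_L$ is not definable at all for a comeager set of $L$.

The work closest to Theorem \ref{thm:intro-Z} is that of Mazur, Rubin and Shlapentokh \cite{MRS24}, who define $\Z$ in the \emph{ring} $\OO_L$ for every non-big $L$. Using \cite{Shl18}, they deduce that the \emph{field} $L$ is undecidable when it is also the union of a tower of Galois extensions, or of extensions of bounded degree. This answered Tarski's question about the constructible numbers. Theorem \ref{thm:intro-universal} removes the extra hypotheses, and together with their theorem it already gives the last sentence of Theorem \ref{thm:intro-Z}. To get the quantifier bounds we adapt their norm argument from units to elliptic curves.

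Our methods do not reach big fields such as $\Q^{\mathrm{ab}}$, whose ring of integers is treated in \cite{Spr26,MRS26}. Nor do they decide Hilbert's Tenth Problem for any infinite extension.

\section{Background from logic and number theory}
\label{sec:background}

\subsection{Degrees and existential formulas}
Formulas are in the language of rings. All fields have characteristic $0$, so we allow rational coefficients and division by nonzero elements. An existential formula stays true in larger fields, and its witnesses generate a finitely generated field. This gives the following principle, which reduces most of our work to number fields.

\begin{lemma}
\label{lem:limit}
Let $L\in\Subfields$, let $\vec a$ be a tuple from $L$, and let $\theta$ be existential. Then $\theta(\vec a)$ holds in $L$ if and only if it holds in some number field $K\subseteq L$ containing $\vec a$. In that case it holds in every field containing $K$.
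\end{lemma}

If $L$ is not big, then some prime power $\ell^a$ does not divide $[L:\Q]$. Choose a number field $K_0\subseteq L$ whose degree has the largest possible $\ell$-part. Then
\begin{equation}
\label{eq:primetol}
\ell\nmid[K':K]\quad\text{for all number fields } K_0\subseteq K\subseteq K'\subseteq L.
\end{equation}

\subsection{Central simple algebras}
Let $K$ be a number field. For a finite place $v$ we write $K_v$ for the completion and $\OO_v$ for its valuation ring, and we normalize $v$ to have value group $\Z$, with $v(0)=\infty$. A central simple $K$-algebra $A$ has \emph{degree} $n$ if $\dim_KA=n^2$. Put $A_v=A\otimes_KK_v$ and
$$\Delta(A)=\{v\text{ finite}: A_v\text{ is not split}\}.$$
We use four classical facts, for which see \cite[\S\S14, 17, 28, 31--33]{Rei}.
\begin{enumerate}[(B1)]
\item The Brauer class of $A$ is determined by the local invariants $\inv_vA\in\Q/\Z$, whose sum over all places is $0$. For a finite extension $K'/K$ and $w\mid v$ we have $\inv_w(A\otimes K')=[K'_w:K_v]\inv_vA$. Every finitely supported family in $\frac1n\Z/\Z$ indexed by the finite places, with sum $0$, comes from an algebra of degree $n$ that is split at the infinite places.
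\item An extension of $K$ of degree $n$ that splits an algebra $A$ of degree $n$ embeds in $A$.
\item (Hasse--Schilling--Maass.) The element $-1$ is a reduced norm from $A$ if and only if $A$ is split at every real place.
\item Let $A_v$ have degree $n$ and index $e$. If $z_1,\dots,z_{n^2}$ is an $\OO_v$-basis of a maximal order of $A_v$, then $\det(\Trd(z_iz_j))$ has valuation $n^2(1-1/e)$. Every order lies in a maximal order.
\end{enumerate}

\subsection{Algebras as variables}
A tuple of $n^6$ structure constants describes an algebra $A$ of dimension $n^2$, and a tuple of $n^2$ coordinates describes an element of it. In formulas we write $A$ and $z\in A$ for such tuples. Each of the following statements is existential, by a formula that depends only on $n$.
\begin{itemize}
\item \emph{$A$ is central simple.} This says that $A$ is associative and unital, and that the natural map $A\otimes A^{\mathrm{op}}\to\End(A)$ has nonzero determinant.
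\item \emph{Two given algebras are isomorphic.} This asks for an invertible matrix that respects multiplication.
\item \emph{The monic polynomial $f$ of degree $n$ is the reduced characteristic polynomial of $z\in A$.} This says that $f^n$ is the characteristic polynomial of left multiplication by $z$. Reduced traces and norms are read off from $f$.
\end{itemize}

\begin{defn}
An algebra $A$ is \emph{admissible} if it is central simple and $-1$ is a reduced norm from $A$. A monic polynomial of degree $n$ \emph{occurs in} an algebra $A$ of degree $n$ if it is the reduced characteristic polynomial of an element of $A$.
\end{defn}

Both notions are existential. By (B3), a central simple algebra over a number field is admissible exactly when it is split at all real places.

\section{The radical of an algebra}
\label{sec:radical}

Fix $n\geq2$. In this section $K$ is any number field and $A$ is a central simple $K$-algebra of degree $n$. The goal is an existential definition, independent of $K$, of
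$$J(A)=\{w\in K: v(w)>0\text{ for all }v\in\Delta(A)\}.$$
We begin by asking which polynomials occur in $A$.

\begin{lemma}
\label{lem:occur}
Let $f\in K[T]$ be monic of degree $n$.
\begin{enumerate}[(i)]
\item If $f$ occurs in $A$ and $v\in\Delta(A)$, then $f$ has no simple root in $K_v$.
\item If $A$ is admissible and $f$ is irreducible over $K_v$ for all $v\in\Delta(A)$, then $f$ occurs in $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that the reduced characteristic polynomial of $z$ has a simple root $\lambda\in K_v$. Consider the right ideal $\{y\in A_v:(z-\lambda)y=0\}$. Over an algebraic closure it becomes the set of $n\times n$ matrices whose columns lie in a fixed line, so it has dimension $n$. If $A_v$ has index $e$, then every right ideal has dimension divisible by $ne$. Thus $e=1$ and $v\notin\Delta(A)$.

(ii) If $\Delta(A)$ is empty, then $A\cong M_n(K)$ and we can use the companion matrix. Otherwise $F=K[T]/(f)$ is a field with local degree $n$ at each $v\in\Delta(A)$. By (B1) it splits $A$, so by (B2) it embeds in $A$. The image of $T$ has minimal polynomial $f$, hence reduced characteristic polynomial $f$.
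\end{proof}

Let $\iota(A,w)$ be the existential formula
$$\exists c\ \big[\,T^n+cT+c\ \text{ and }\ T^n+wT^{n-1}+c\ \text{ both occur in }A\,\big].$$
It defines a set that lies between $J(A)$ and the intersection of the valuation rings at $\Delta(A)$.

\begin{lemma}
\label{lem:iota}
If $\iota(A,w)$ holds in $K$, then $v(w)\geq0$ for all $v\in\Delta(A)$. If $A$ is admissible and $w\in J(A)$, then $\iota(A,w)$ holds in $K$.
\end{lemma}

\begin{proof}
Let $c$ be a witness and let $v\in\Delta(A)$. If $v(c)<0$, then $c^{-1}T^n+T+1$ lies in $\OO_v[T]$ and reduces to $T+1$. Hensel's lemma gives it a simple root in $K_v$, against Lemma \ref{lem:occur}(i). So $v(c)\geq0$. Now suppose $v(w)<0$. Substituting $T=wU$ in the second polynomial and dividing by $w^n$ gives $U^n+U^{n-1}+cw^{-n}$. This reduces to $U^{n-1}(U+1)$, so again there is a simple root in $K_v$, a contradiction.

For the second claim, choose $c$ with $v(c)=1$ for all $v\in\Delta(A)$. Both polynomials are then Eisenstein at every $v\in\Delta(A)$, and Lemma \ref{lem:occur}(ii) applies.
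\end{proof}

It remains to exclude units. For this we use the fact that an order in a non-split algebra never has unit discriminant.

\begin{defn}
Let $\rho(A,w)$ be the existential formula asserting that there are $z_1,\dots,z_{n^2}\in A$ and scalars $\gamma_{ijk}$, $\delta$ such that
$$z_1=1,\qquad z_iz_j=\sum_k\gamma_{ijk}z_k,\qquad \delta=\det(\Trd(z_iz_j))\neq0,$$
and such that $\iota(A,w)$, $\iota(A,w^{n^2}/\delta)$ and all the $\iota(A,w\gamma_{ijk})$ hold.
\end{defn}

\begin{prop}
\label{prop:rho}
If $\rho(A,w)$ holds in $K$, then $w\in J(A)$. If $A$ is admissible, the converse is also true.
\end{prop}

\begin{proof}
Assume $\rho(A,w)$, and let $v\in\Delta(A)$. By Lemma \ref{lem:iota} we have $v(w)\geq0$. Suppose $v(w)=0$. The same lemma gives $v(\gamma_{ijk})\geq0$ and $v(\delta)\leq0$. Since $\delta\neq0$, the $z_i$ form a basis of $A$, so $\bigoplus_i\OO_vz_i$ is an order in $A_v$. It lies in a maximal order, and so (B4) gives $v(\delta)\geq n^2(1-1/e)>0$, where $e>1$ is the index of $A_v$. This is a contradiction.

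Conversely, let $A$ be admissible and $w\in J(A)$. For each $v\in\Delta(A)$ choose a maximal order of $A_v$ and an $\OO_v$-basis of it that begins with $1$. Being a basis of a given lattice is an open condition. By weak approximation, there is therefore a basis $z_1=1,z_2,\dots,z_{n^2}$ of $A$ that is a basis of each of these orders. For $v\in\Delta(A)$ we then have $v(\gamma_{ijk})\geq0$, and $v(\delta)<n^2$ by (B4). So $w$, $w^{n^2}/\delta$ and all the $w\gamma_{ijk}$ lie in $J(A)$, and Lemma \ref{lem:iota} finishes the proof.
\end{proof}

\section{Reciprocity and the universal definition}
\label{sec:universal}

Fix $m\geq2$, and take $n=m$ in the previous section. By (B1) there is a central simple $\Q$-algebra $B$ of degree $m$ with
$$\inv_2B=\tfrac1m,\qquad\inv_3B=-\tfrac1m,$$
and with all other invariants $0$. Fix rational structure constants for $B$.

\begin{defn}
Let $\nu_m(x)$ be the existential formula asserting that there are admissible algebras $A,A'$ of degree $m$ and scalars $\alpha,\beta,\alpha',\beta'$ such that
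\begin{enumerate}[(a)]
\item $M_m(A)\cong A'\otimes B$;
\item $\rho(A,\alpha)$, $\rho(A,\beta)$ and $\alpha/2+\beta x=1$;
\item $\rho(A',\alpha')$, $\rho(A',\beta')$ and $\alpha'/3+\beta'x=1$.
\end{enumerate}
\end{defn}

Over a number field $K$, condition (a) says that $\inv_vA=\inv_vA'+\inv_v(B\otimes K)$ for all $v$.

\begin{prop}
\label{prop:nu}
Let $K$ be a number field of degree $d$, and let $x\in K$.
\begin{enumerate}[(i)]
\item If $x\notin\OO_K$, then $\nu_m(x)$ holds in $K$.
\item If $x\in\OO_K$ and $\nu_m(x)$ holds in $K$, then $m\mid d$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Choose a finite place $v_0$ with $v_0(x)<0$. For a prime $p$, put $d_p(v)=[K_v:\Q_p]$ if $v\mid p$, and $d_p(v)=0$ otherwise. Thus $\sum_vd_p(v)=d$. Put $d_0(v_0)=d$, and $d_0(v)=0$ for $v\neq v_0$. By (B1) there are admissible algebras $A,A'$ of degree $m$ with
$$\inv_vA=\frac{d_2(v)-d_0(v)}m,\qquad\inv_vA'=\frac{d_3(v)-d_0(v)}m.$$
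Since $\inv_v(B\otimes K)=(d_2(v)-d_3(v))/m$, condition (a) holds.

The set $\Delta(A)$ contains only places above $2$ and possibly $v_0$. By weak approximation, choose $\beta$ close to $1/x$ at $v_0$ and close to $0$ at all places $v\neq v_0$ above $2$. Put $\alpha=2(1-\beta x)$. At $v_0$, the element $\beta$ has positive valuation and $\alpha$ is close to $0$. At the other places above $2$, the element $\beta$ is close to $0$ and $\alpha$ is close to $2$. Hence $\alpha,\beta\in J(A)$, and (b) holds by Proposition \ref{prop:rho}. The same argument with $3$ in place of $2$ gives (c).

(ii) Take witnesses in $K$. If some $v\in\Delta(A)$ did not lie above $2$, then Proposition \ref{prop:rho} would give $v(\alpha/2)>0$ and $v(\beta x)>0$, contradicting (b). So every place in $\Delta(A)$ lies above $2$. Likewise every place in $\Delta(A')$ lies above $3$. For $v\mid2$, condition (a) now gives $\inv_vA=[K_v:\Q_2]/m$. All other invariants of $A$ vanish, including the real ones, because $A$ is admissible. By reciprocity,
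$$0=\sum_v\inv_vA=\sum_{v\mid2}\frac{[K_v:\Q_2]}m=\frac dm\qquad\text{in }\Q/\Z.\qedhere$$
\end{proof}

\begin{thm}
\label{thm:universal}
The universal formula $\neg\nu_m(X)$ defines $\OO_L$ in every $L\in\Subfields$ with $m\nmid[L:\Q]$.
\end{thm}

\begin{proof}
If $x\in L\setminus\OO_L$, then $\nu_m(x)$ holds in $\Q(x)$ by Proposition \ref{prop:nu}(i), and hence in $L$. Conversely, if $\nu_m(x)$ holds in $L$, then by Lemma \ref{lem:limit} it holds in a number field $K\subseteq L$. Since $m\nmid[K:\Q]$, Proposition \ref{prop:nu}(ii) shows that $x$ is not integral.
\end{proof}

This settles the question of uniformity for families of number fields specified by their degrees.

\begin{cor}
\label{cor:degrees}
Let $D$ be a nonempty set of positive integers. There is a universal formula, without parameters, that defines $\OO_K$ in all number fields $K$ with $[K:\Q]\in D$ if and only if some positive integer divides no member of $D$.
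\end{cor}

\begin{proof}
Sufficiency is Theorem \ref{thm:universal}. Suppose instead that every positive integer divides a member of $D$, and that an existential formula $\psi$ defines $K\setminus\OO_K$ whenever $[K:\Q]\in D$. Then $\psi$ holds in $\Qbar$ for infinitely many elements. By quantifier elimination it holds for all but finitely many, and so for some $x\in\Z$. Thus $\psi(x)$ holds in some number field $K_1$. Choose $d\in D$ divisible by $[K_1:\Q]$, and a field $K\supseteq K_1$ of degree $d$ over $\Q$. Then $\psi(x)$ holds in $K$, a contradiction.
\end{proof}

\section{Defining $\Z$ and all arithmetical sets}
\label{sec:Z}

\subsection{A test for rational integers}
We use the following theorem, proved independently by Koymans and Pagano \cite{KP25} and by Zywina \cite[Theorem 1.1]{Zyw25}: \emph{over every number field there is an elliptic curve of rank exactly $1$.}

In the coordinates $s=-X/Y$ and $t=-1/Y$, the curve $E:Y^2=X^3+aX+b$ has equation
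\begin{equation}
\label{eq:curve}
t=s^3+ast^2+bt^3,
\end{equation}
with the origin at $(0,0)$. Suppose that $a$ and $b$ are integral in a finite extension of $\Q_\ell$. The points at which $s$ and $t$ have positive valuation form the formal group of $E$ \cite[Chapter IV]{Sil}. For such a point $P$ and for $k\in\Z$,
\begin{equation}
\label{eq:formal}
t=s^3+\cdots,\qquad s(kP)=ks+\cdots,\qquad\log P=s+\sum_{j\geq2}\frac{c_j}js^j,
\end{equation}
where the dots stand for terms of higher order in $s$. Their coefficients, and the $c_j$, lie in $\Z[a,b]$. Every point of $E(\Qbar_\ell)$ has a positive multiple in the formal group, so $\log$ extends to a homomorphism $E(\Qbar_\ell)\to\Qbar_\ell$. Let $v_\ell$ be the valuation on $\Qbar_\ell$ with $v_\ell(\ell)=1$. Since $v_\ell(j)\leq j-1$, points of the formal group satisfy
\begin{equation}
\label{eq:log}
v_\ell(\log P-s)\geq2v_\ell(s)-1\qquad\text{whenever }v_\ell(s)\geq1.
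\end{equation}

Write $\OO_{L,\ell}$ for the ring of elements of $L$ that are integral at all places above $\ell$. The next proposition is an elliptic version of the norm argument in \cite{MRS24}. The use of ratios of formal parameters to approximate integers is familiar from \cite{Poo02}.

\begin{prop}
\label{prop:test}
Suppose that some power of the prime $\ell$ does not divide $[L:\Q]$. Let $\jj$ be an ideal of $\OO_{L,\ell}$ that contains $\ell$, and whose elements have positive valuation at every place above $\ell$. Then an element $x\in\OO_L$ lies in $\Z$ if and only if the following holds.
\begin{itemize}
\item[$(*)$] For all $a,b\in\jj$ with $4a^3+27b^2\neq0$, and for every solution $(s,t)\in\jj^2$ of \eqref{eq:curve}, there is a solution $(s',t')\in\jj^2$ of \eqref{eq:curve} with $\ell(s'-xs)\in s^2\jj$.
\end{itemize}
\end{prop}

\begin{proof}
Let $x\in\Z$. The point $P=(s,t)$ lies in the formal group at every place above $\ell$, and hence so does $xP=(s',t')$. By \eqref{eq:formal}, both $s'$ and $t'$ lie in $s\OO_{L,\ell}\subseteq\jj$, and $\ell(s'-xs)\in\ell s^2\OO_{L,\ell}\subseteq s^2\jj$. So $(*)$ holds.

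Conversely, assume $(*)$. Choose a number field $K\subseteq L$ that contains $x$ and the field $K_0$ of \eqref{eq:primetol}, and an elliptic curve $E/K$ of rank $1$. After scaling we may assume $a,b\in\ell\OO_K$. Let $P\in E(K)$ have infinite order. Replacing $P$ by a multiple, we may assume that for every embedding $\sigma:K\to\Qbar_\ell$ the point $\sigma P$ lies in the formal group, with $v_\ell(s(\sigma P))\geq2$. By \eqref{eq:log} we have $\log\sigma P\neq0$.

Fix $r\geq1$ and write $\ell^rP=(s,t)$. By \eqref{eq:formal} and induction on $r$, we have $v_\ell(\sigma s)\geq r+2$ for all $\sigma$. In particular $s,t\in\jj$. So $(*)$ provides a point $Q=(s',t')$, defined over a finite extension $K'$ of $K$ inside $L$. The degree $d=[K':K]$ is prime to $\ell$.

Let $\tau:K'\to\Qbar_\ell$ extend $\sigma$. Then $\tau Q$ lies in the formal group, and $v_\ell(\tau s'-\sigma(xs))\geq2r+3$. Since $x$ is integral, it follows that $v_\ell(\tau s')\geq r+2$. Applying \eqref{eq:log} to $\tau Q$ and to $\ell^r\sigma P$, we get
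$$v_\ell\big(\log\tau Q-\ell^r\sigma(x)\log\sigma P\big)\geq2r.$$
Let $R\in E(K)$ be the trace of $Q$. Summing over the $d$ extensions $\tau$ of $\sigma$ gives
$$v_\ell\big(\log\sigma R-d\ell^r\sigma(x)\log\sigma P\big)\geq2r.$$
As $E(K)$ has rank $1$, we have $R=qP$ in $E(K)\otimes\Q$ for some $q\in\Q$. Thus $\log\sigma R=q\log\sigma P$, and
$$v_\ell\Big(\sigma(x)-\frac q{d\ell^r}\Big)\geq r-v_\ell(\log\sigma P).$$
The rational number $q/(d\ell^r)$ does not depend on $\sigma$, and $P$ does not depend on $r$. Letting $r\to\infty$, we see that all the conjugates $\sigma(x)$ are equal. So $x\in\Q\cap\OO_L=\Z$.
\end{proof}

\begin{thm}
\label{thm:Z}
If $L$ is not big, then $\Z$ is $\forall\exists\forall$-definable in $L$ without parameters, and the theory of $L$ is undecidable. If the Galois closure of $L$ over $\Q$ is not big, then $\Z$ is $\forall\exists$-definable in $L$ without parameters, and the $\exists\forall\exists$-theory of $L$ is undecidable.
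\end{thm}

\begin{proof}
Choose a prime power $n=\ell^a$ that does not divide $[L:\Q]$. The condition $x\in\OO_L$ is universal by Theorem \ref{thm:universal}, so it remains to express $(*)$ for a suitable $\jj$.

First take $\jj=\ell\OO_{L,\ell}$. By the Chinese remainder theorem,
$$\jj=\{w\in L:\ w(1+\ell u)=\ell u'\text{ for some }u,u'\in\OO_L\}.$$
So $\jj$ is $\exists\forall$-definable, and $(*)$ is a $\forall\exists\forall$-condition.

Now suppose that the Galois closure is not big, and choose $n$ so that it does not divide the degree of the Galois closure. A local degree of a number field divides the degree of its Galois closure. Hence no local degree of a number field $K\subseteq L$ is divisible by $n$. Choose distinct primes $p_1,p_2\neq\ell$. Let $B_i$ be a $\Q$-algebra of degree $n$ with invariant $1/n$ at $\ell$, invariant $-1/n$ at $p_i$, and invariant $0$ elsewhere. Then $B_i\otimes K$ is admissible, and $\Delta(B_i\otimes K)$ is the set of all places above $\ell$ and $p_i$. By weak approximation,
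$$J(B_1\otimes K)+J(B_2\otimes K)=\{w\in K:v(w)>0\text{ for all }v\mid\ell\}.$$
Let $\jj$ be the set of all elements of $L$ with positive valuation at every place above $\ell$. By Proposition \ref{prop:rho} and Lemma \ref{lem:limit}, it is existentially definable. With this $\jj$, the condition $(*)$ is $\forall\exists$.

The statements on undecidability follow from the undecidability of Hilbert's Tenth Problem over $\Z$.
\end{proof}

\subsection{The definable sets of a non-big field}
We identify elements of $\Qbar$ and of $\Q[T]$ with their integer codes whenever we speak of computability.

\begin{lemma}
\label{lem:copy}
Every $L\in\Subfields$ is isomorphic to some $L'\in\Subfields$ that is computable from $\Rt(L)$.
\end{lemma}

\begin{proof}
List $\Qbar$ as $c_1,c_2,\dots$, and put $K_0=\Q$. Let $K_i=K_{i-1}(c_i)$ if this field embeds in $L$, and let $K_i=K_{i-1}$ otherwise. The set $\Rt(L)$ decides which case holds. The union $L'$ embeds in $L$ by compactness. So $c_i\in L'$ if and only if $c_i$ was accepted at step $i$, and $L'$ is computable from $\Rt(L)$. Also $L'\subseteq L''$ for some conjugate $L''$ of $L$. Every $c_i\in L''$ is accepted, so $L'=L''$.
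\end{proof}

\begin{thm}
\label{thm:allsets}
Suppose that $L$ is not big and is computable from $\Rt(L)$. A set $R\subseteq L^k$ is definable without parameters if and only if it is invariant under $\Aut(L)$ and arithmetical in $\Rt(L)$.
\end{thm}

\begin{proof}
Necessity is clear. For sufficiency, recall that $\Z$ and $\OO_L$ are definable without parameters. So formulas may quantify over codes and use any arithmetical relation between them.

\emph{Step 1: evaluating polynomials.} For $\alpha,y\in\OO_L$ and $f\in\Z[T]$, we claim that
$$y=f(\alpha)\iff y-f(j)\in(\alpha-j)\OO_L\ \text{ for all }j\in\Z.$$
Indeed, the right side says that $y-f(\alpha)$ is divisible by every $\alpha-j$. For large $j$ the quotient is an algebraic integer whose conjugates all have absolute value less than $1$, so it is $0$. This proves the claim. After clearing denominators, we see that $y=f(\alpha)$ is a definable relation between $y\in L$, $\alpha\in\OO_L$ and the code of $f\in\Q[T]$.

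Every element of $L$ has the form $f(\alpha)$. So $g\in\Rt(L)$ if and only if $(g\circ f)(\alpha)=0$ for some such $f$ and $\alpha$, and the set of codes of $\Rt(L)$ is definable. Hence so is every relation on codes that is arithmetical in $\Rt(L)$.

\emph{Step 2: matching codes with elements.} Write $[a]$ for the element of $\Qbar$ with code $a$. For $[a]\in\OO_L$ and $\alpha\in\OO_L$, let $\Gamma(a,\alpha)$ be the following statement: whenever $[b]\in\OO_L$ and $f\in\Q[T]$ satisfy $f([b])=[a]$, the minimal polynomial of $[b]$ has a root $\beta\in\OO_L$ with $f(\beta)=\alpha$. By Step 1, the relation $\Gamma$ is definable.

It says that $[a]\mapsto\alpha$ extends to an embedding in $L$ of each number subfield of $L$ containing $[a]$. By compactness, this holds if and only if $[a]\mapsto\alpha$ extends to an embedding $L\to L$. Such an embedding is surjective, since it permutes the roots in $L$ of each nonzero rational polynomial. So $\Gamma(a,\alpha)$ holds exactly when some automorphism of $L$ takes $[a]$ to $\alpha$.

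\emph{Step 3.} Let $R$ be invariant and arithmetical in $\Rt(L)$. Any tuple from $L$ lies in $\Q(\alpha)$ for some $\alpha\in\OO_L$. Therefore $(y_1,\dots,y_k)\in R$ if and only if there are $\alpha\in\OO_L$, a code $a$, and $f_1,\dots,f_k\in\Q[T]$ such that
$$\Gamma(a,\alpha),\qquad y_i=f_i(\alpha)\ \text{ for all }i,\qquad\big(f_1([a]),\dots,f_k([a])\big)\in R.$$
The last condition involves only codes, and is arithmetical in $\Rt(L)$. So $R$ is definable.
\end{proof}

\section{The limits of one-quantifier definability}
\label{sec:limits}

In this section formulas may have parameters. As in \cite{EMSW}, we defeat an existential formula by adjoining a new point to a variety. Here the new point must also respect a constraint on the degree or on the splitting of primes. Call $(C,x,P)$ a \emph{marked curve} over a number field $K$ if $C$ is a smooth, geometrically integral affine curve over $K$, the function $x$ is regular and nonconstant on $C$, and $P\in C(K)$.

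\begin{lemma}
\label{lem:curve}
Let $\psi(X)$ be an existential formula with parameters from $L\in\Subfields$, and let $\Sigma\subseteq L$ be an infinite set of elements satisfying $\psi$ in $L$. Then there are a number field $K\subseteq L$ containing the parameters and a marked curve $(C,x,P)$ over $K$ with the following properties: $x(P)\in\Sigma$, and $\psi(x(P'))$ holds in $F$ for every field $F\supseteq K$ and every $P'\in C(F)$.
\end{lemma}

\begin{proof}
We may assume that $\psi$ describes the projection of an affine algebraic set $V$ to its first coordinate $x$. Choose one point of $V(L)$ above each element of $\Sigma$, and let $W$ be a positive-dimensional irreducible component of the Zariski closure of the chosen points. These points are dense in $W$, and $x$ takes infinitely many values on them. So at one of them, say $P$, the variety $W$ is smooth and $dx\neq0$.

Extend $x-x(P)$ to a regular system of parameters at $P$. Near $P$, the other parameters cut out a smooth curve on which $x$ is nonconstant. Let $C$ be a connected affine neighborhood of $P$ in that curve. It is smooth and has a rational point, so it is geometrically integral. All of these data are defined over some number field $K\subseteq L$.
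\end{proof}

\subsection{Non-big fields with no existential definition}

\begin{lemma}
\label{lem:degn}
Let $(C,x,P)$ be a marked curve over $K$. For every sufficiently large $n$ there are an extension $K'/K$ of degree $n$ and a point $P'\in C(K')$ with $x(P')\notin\OO_{K'}$.
\end{lemma}

\begin{proof}
Let $\overline C$ be the smooth completion of $C$, of genus $g$, and let the closed point $Q$ be a pole of $x$. For $n\geq2g+\deg Q$, the Riemann--Roch theorem gives a function $t$ that vanishes at $Q$ and has polar divisor exactly $nP$. Thus $[K(C):K(t)]=n$. Since $x$ has a pole above $t=0$, it is not integral over the local ring $K[t]_{(t)}$. So some coefficient $h(t)$ of its characteristic polynomial over $K(t)$ has a pole at $t=0$.

By Hilbert's Irreducibility Theorem, for all $c\in K$ outside a thin set, the fiber $t^{-1}(c)$ is a single closed point $P'$ of degree $n$, lying in $C$. No thin subset of $K$ contains $\Z$ \cite[Proposition 3.2.1 and Theorem 3.4.4]{Ser}, and so none contains $2^k\Z$. We may therefore take $c$ to be nonzero and as close to $0$ in $\Z_2$ as we wish. Then $h(c)$ is not integral. It is a coefficient of the characteristic polynomial of $x(P')$ over $K$, so $x(P')$ is not integral either.
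\end{proof}

\begin{thm}
\label{thm:notexist}
The ring $\OO_L$ is universally but not existentially definable in $L$ in each of the following cases:
\begin{enumerate}[(i)]
\item $L$ is the fixed field of a Sylow pro-$\ell$ subgroup of $\operatorname{Gal}(\Qbar/\Q)$;
\item $L$ belongs to a certain comeager subset of $X_m$, for a given $m\geq2$.
\end{enumerate}
\end{thm}

\begin{proof}
In case (i) we have $\ell\nmid[L:\Q]$, so Theorem \ref{thm:universal} gives the universal definition in both cases. If $\OO_L$ is existentially definable, then by Lemma \ref{lem:curve} there is a marked curve over a number field $K$ such that
\begin{equation}
\label{eq:trapped}
K\subseteq L\qquad\text{and}\qquad x(C(L))\subseteq\OO_L.
\end{equation}

(i) Apply Lemma \ref{lem:degn} with $n$ prime to $\ell$. The algebra $L\otimes_KK'$ is a product of fields whose degrees over $L$ are powers of $\ell$ and add up to $n$. One of these degrees is $1$, so $K'$ embeds in $L$ over $K$. The image of $P'$ contradicts \eqref{eq:trapped}.

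(ii) There are countably many marked curves. For each one, the set $N$ of $L\in X_m$ satisfying \eqref{eq:trapped} is closed, so it is enough to show that $N$ has empty interior in $X_m$. Let $L\in N$. Consider a basic neighborhood of $L$, consisting of the fields in $X_m$ that contain $a_1,\dots,a_r$ and omit $b_1,\dots,b_s$. Put $K_1=K(a_1,\dots,a_r)\subseteq L$. Apply Lemma \ref{lem:degn} over $K_1$, with $n$ a prime larger than $m$ and than every $[K_1(b_j):K_1]$. The resulting field $K'$ omits each $b_j$, and $m\nmid n[K_1:\Q]$. So $K'$ lies in the neighborhood but not in $N$.
\end{proof}

The same fields show that some dependence on $m$ is unavoidable in Theorem \ref{thm:universal}, even if arbitrary formulas are allowed. The fixed field of a Sylow pro-$\ell$ subgroup has no proper extension of degree less than $\ell$, so a nonprincipal ultraproduct of these fields over all $\ell$ is algebraically closed. One formula defining all of their rings of integers would define an infinite and coinfinite subset of that ultraproduct, which is impossible.

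\subsection{Big fields with finite local degrees}
We now show that a first-order definition of $\OO_L$ cannot always be improved to a universal one. For Galois $L$, first-order definability in the next proposition is a case of \cite{Shl18}. Section \ref{sec:radical} gives a quick proof.

\begin{prop}
\label{prop:AE}
If every finite place of $L$ has finite local degree over $\Q$, then $\OO_L$ is $\forall\exists$-definable in $L$.
\end{prop}

\begin{proof}
Consider the following $\forall\exists$-condition on $x$: for every admissible algebra $A$ of degree $2$ and every $w$, the formula $\rho(A,w)$ implies $\rho(A,xw)$. It holds for $x\in\OO_L$, by Lemma \ref{lem:limit} and Proposition \ref{prop:rho}.

Suppose that $x$ has a pole at a place $u$ of $L$. Choose a number field $K\subseteq L$ containing $x$ in which the local degree of $u$ is already attained, and let $v$ be the place of $K$ below $u$. Let $A$ be an admissible quaternion algebra over $K$ that ramifies at $v$ and at one other finite place. Let $w\in K$ be a uniformizer at both places. Then $\rho(A,w)$ holds, and $v(xw)\leq0$. In every number field $K'$ between $K$ and $L$, the place below $u$ has completion $K_v$, so it lies in $\Delta(A\otimes K')$. Hence $\rho(A,xw)$ fails in every such $K'$, and so in $L$.
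\end{proof}

Let $S$ be a finite set of rational primes. Call an extension $K'/K$ of number fields \emph{$S$-split} if every place of $K$ above $S$ splits completely in $K'$. We need the following case of a theorem of Moret-Bailly \cite[Th\'eor\`eme 1.3]{MB89}. His incompleteness hypothesis holds because nothing is required at the infinite places.

\begin{thm}[Moret-Bailly]
\label{thm:MB}
Let $K$ be a number field and $R=\OO_K[1/p:p\in S]$. Let $\mathcal X$ be an integral separated scheme of finite type over $R$ that surjects onto $\Spec R$ and has smooth, geometrically integral generic fiber. For each $v$ above $S$, let $\Omega_v\subseteq\mathcal X(K_v)$ be nonempty and open. Then there are an $S$-split extension $K'/K$ and a point of $\mathcal X$ over the integral closure of $R$ in $K'$ whose image under each $K$-embedding $K'\to K_v$ lies in $\Omega_v$, for every $v$ above $S$.
\end{thm}

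\begin{lemma}
\label{lem:split}
Let $(C,x,P)$ be a marked curve over $K$, and let $c\in K$. Suppose that $x(P)-c$ is integral at all places above $S$. Then there are an $S$-split extension $K'/K$ and a point $P'\in C(K')$ with $x(P')-c\in\OO_{K'}$.
\end{lemma}

\begin{proof}
Replacing $x$ by $x-c$, we may assume $c=0$. Let $\mathcal Y$ be the normalization of $\Spec R[x]$ in $K(C)$. It is finite and surjective over the affine line over $R$, so its fibers over $\Spec R$ are infinite. Its generic fiber consists of $C$ and finitely many further points, whose closure in $\mathcal Y$ meets each fiber in a finite set. Remove this closure to obtain $\mathcal X$. Then $\mathcal X$ surjects onto $\Spec R$, has generic fiber $C$, and carries $x$ as a regular function. For $v$ above $S$, the open set $\Omega_v=\{Q\in C(K_v):v(x(Q))\geq0\}$ contains $P$. Theorem \ref{thm:MB} gives a point at which $x$ is integral both away from $S$ and above $S$.
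\end{proof}

\begin{thm}
\label{thm:neither}
There is a Galois extension $L/\Q$, all of whose local degrees are finite, in which $\OO_L$ is $\forall\exists$-definable but neither universally nor existentially definable.
\end{thm}

\begin{proof}
Say that an algebraic number has \emph{type} $0$ if it is integral, and type $1$ otherwise. List all pairs $(\psi_i,\epsilon_i)$, where $\psi_i(X)$ is an existential formula with parameters from $\Qbar$ and $\epsilon_i\in\{0,1\}$, so that each pair appears infinitely often. Let $S_i$ be the set of the first $i$ primes.

We build number fields $\Q=K_1\subseteq K_2\subseteq\cdots$, each Galois over $\Q$. At stage $i$, suppose that the parameters of $\psi_i$ lie in $K_i$, and that there is an $S_i$-split extension $K'/K_i$ in which $\psi_i$ holds for some element of type $\epsilon_i$. Then let $K_{i+1}$ be the Galois closure of one such $K'$ over $\Q$. Otherwise let $K_{i+1}=K_i$. In either case $K_{i+1}/K_i$ is $S_i$-split, since it is a compositum of $S_i$-split extensions.

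Put $L=\bigcup_iK_i$. Every finite extension of $K_i$ inside $L$ is $S_i$-split. So all local degrees of $L$ are finite, and Proposition \ref{prop:AE} gives a $\forall\exists$-definition of $\OO_L$.

Suppose that an existential formula $\psi$ defines in $L$ the set of elements of one type, and let $\epsilon$ be the other type. Choose $i$ such that $(\psi_i,\epsilon_i)=(\psi,\epsilon)$ and the parameters of $\psi$ lie in $K_i$.
\begin{itemize}
\item If $\psi$ defines $\OO_L$, put $\Sigma=\Z$ and $c=1/q$ for some prime $q\notin S_i$.
\item If $\psi$ defines $L\setminus\OO_L$, put $\Sigma=\{1/q:q\notin S_i\text{ prime}\}$ and $c=0$.
\end{itemize}
Lemma \ref{lem:curve} gives a marked curve over a number field $K\subseteq L$, which we may enlarge to contain $K_i$, with $x(P)\in\Sigma$. In both cases $x(P)-c$ is integral above $S_i$. By Lemma \ref{lem:split}, there is an $S_i$-split extension $K'/K$ in which $\psi$ holds for an element of $c+\OO_{K'}$. That element has type $\epsilon$, and $K'/K_i$ is $S_i$-split. So at stage $i$ we adjoined an element of type $\epsilon$ that satisfies $\psi$ in $K_{i+1}$, and hence in $L$. This is a contradiction.
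\end{proof}

By Theorem \ref{thm:universal}, this field $L$ must be big. So bounds on local degrees are enough for a first-order definition of $\OO_L$, but not for a universal one, whereas a single missing divisor of the global degree is enough for both. It remains open whether $\OO_L$ is existentially definable in particular non-big Galois fields, such as the field of constructible numbers.

\begin{thebibliography}{EMSW23}

\bibitem[BB26]{BB26} M.~Bhargava and A.~Burungale, \emph{Hilbert's tenth problem over totally real number fields}, arXiv:2612.08971.

\bibitem[Daa21]{Daa21} N.~Daans, \emph{Universally defining finitely generated subrings of global fields}, Doc. Math. \textbf{26} (2021); arXiv:1812.04372.

\bibitem[Dit18]{Dit18} P.~Dittmann, \emph{Irreducibility of polynomials over global fields is diophantine}, Compos. Math. \textbf{154} (2018), 761--772.

\bibitem[DF21]{DF21} P.~Dittmann and A.~Fehm, \emph{Non-definability of rings of integers in most algebraic fields}, Notre Dame J. Form. Log. \textbf{62} (2021); arXiv:2011.14367.

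\bibitem[EMSW23]{EMSW} K.~Eisentr\"ager, R.~Miller, C.~Springer and L.~Westrick, \emph{A topological approach to undefinability in algebraic extensions of $\Q$}, Bull. Symb. Log. \textbf{29} (2023); arXiv:2010.09551.

\bibitem[Fuk12]{Fuk12} K.~Fukuzaki, \emph{Definability of the ring of integers in some infinite algebraic extensions of the rationals}, Math. Log. Q. \textbf{58} (2012), 317--332.

\bibitem[Hu26]{Hu26} G.~Hu, \emph{Diophantine definitions of nonsplitting for central simple algebras over global fields}, arXiv:2611.10924.

\bibitem[Koe16]{K16} J.~Koenigsmann, \emph{Defining $\Z$ in $\Q$}, Ann. of Math. \textbf{183} (2016), 73--93.

\bibitem[KP25]{KP25} P.~Koymans and C.~Pagano, \emph{Elliptic curves of rank one over number fields}, arXiv:2505.16910.

\bibitem[MRS24]{MRS24} B.~Mazur, K.~Rubin and A.~Shlapentokh, \emph{Defining $\Z$ using unit groups}, Acta Arith. \textbf{214} (2024); arXiv:2303.02521.

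\bibitem[MRS26]{MRS26} B.~Mazur, K.~Rubin and A.~Shlapentokh, \emph{The first-order theory of the ring of integers of any abelian extension of $\Q$ is undecidable}, arXiv:2611.19103.

\bibitem[MB89]{MB89} L.~Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem II}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989), 181--194.

\bibitem[OAI26]{OAI} OpenAI, \emph{Hilbert's tenth problem over the rational numbers}, preprint, 2026.

\bibitem[Par13]{P13} J.~Park, \emph{A universal first-order formula defining the ring of integers in a number field}, Math. Res. Lett. \textbf{20} (2013), 961--980.

\bibitem[Poo02]{Poo02} B.~Poonen, \emph{Using elliptic curves of rank one towards the undecidability of Hilbert's tenth problem over rings of algebraic integers}, Algorithmic Number Theory (Sydney, 2002), Springer, 33--42.

\bibitem[Poo09]{Poo09} B.~Poonen, \emph{Characterizing integers among rational numbers with a universal-existential formula}, Amer. J. Math. \textbf{131} (2009), 675--682.

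\bibitem[Rei75]{Rei} I.~Reiner, \emph{Maximal Orders}, Academic Press, 1975.

\bibitem[Rob49]{Rob49} J.~Robinson, \emph{Definability and decision problems in arithmetic}, J. Symbolic Logic \textbf{14} (1949), 98--114.

\bibitem[Rob59]{Rob59} J.~Robinson, \emph{The undecidability of algebraic rings and fields}, Proc. Amer. Math. Soc. \textbf{10} (1959), 950--957.

\bibitem[Rum80]{Rum80} R.~Rumely, \emph{Undecidability and definability for the theory of global fields}, Trans. Amer. Math. Soc. \textbf{262} (1980), 195--217.

\bibitem[Ser08]{Ser} J.-P.~Serre, \emph{Topics in Galois Theory}, 2nd ed., A K Peters, 2008.

\bibitem[Shl18]{Shl18} A.~Shlapentokh, \emph{First-order decidability and definability of integers in infinite algebraic extensions of the rational numbers}, Israel J. Math. \textbf{226} (2018), 579--633.

\bibitem[Sil09]{Sil} J.~H.~Silverman, \emph{The Arithmetic of Elliptic Curves}, 2nd ed., Springer, 2009.

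\bibitem[Spr26]{Spr26} C.~Springer, \emph{Definability and undecidability via the torsion subgroup of units}, arXiv:2609.27210.

\bibitem[Vid00]{Vid00} C.~Videla, \emph{Definability of the ring of integers in pro-$p$ Galois extensions of number fields}, Israel J. Math. \textbf{118} (2000), 1--14.

\bibitem[Zyw25]{Zyw25} D.~Zywina, \emph{Rank one elliptic curves and rank stability}, arXiv:2505.16960.

\end{thebibliography}

\end{document}
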